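\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,stmaryrd,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Note}[theorem]{Note}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sn}[1]{\llbracket #1\rrbracket}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\title[The KPZ exponent for driven lattice gases]{Driven lattice gases with speed change: the KPZ exponent by multiscale averaging}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider conservative lattice gases on $\Z$ with general local jump rates and a product invariant measure. The particles may also be coupled to a dynamical network. When the macroscopic flux has non-zero curvature, the diffusivity $D(t)$ is predicted to grow like $t^{1/3}$. For general rates the known bounds are $t^{1/4}$ and $t^{1/2}$, in the sense of Laplace transforms. We prove that $D(t)$ is of order $t^{1/3}$ up to powers of $\log t$, for all large $t$, and without logarithms if the flux is quadratic. Neither integrability nor monotonicity is assumed. The proof compares the dynamics with the totally asymmetric simple exclusion process. It averages out the fast variables on all dyadic scales, with explicit dependence on the scale, and then averages over two approximate symmetries to remove the affine part of the flux.

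\vspace{5pt}
{\sc AMS Classification (MSC 2020).} 60K35, 82C22, 82C70, 47D07.
\end{abstract}

\section{Introduction}
In a one-dimensional driven system with a single conserved quantity, a small density perturbation travels at the speed $J'(\rho)$, where $J$ is the mean current as a function of the density. Van Beijeren, Kutner and Spohn \cite{vBKS} predicted in 1985 that, whenever $J''(\rho)\neq0$, the perturbation spreads over a distance $t^{2/3}$. Equivalently, the time-dependent diffusivity $D(t)$ grows like $t^{1/3}$. This is the Kardar--Parisi--Zhang (KPZ) exponent \cite{KPZ}, and the point of the prediction is that it should not depend on the microscopic rules.

The systems for which the exponent has been established all have special structure. Bal\'azs and Sepp\"al\"ainen \cite{BS} proved it for nearest-neighbour exclusion, and \cite{FS} identified the scaling limit in the totally asymmetric case (TASEP). Arguments based on monotone couplings cover some zero-range processes \cite{BKS}, the stochastic Burgers equation \cite{BQS} and a class of interacting diffusions \cite{LNS}. Quastel and Valk\'o \cite{QV07,QV08} used a comparison theorem of Sethuraman \cite{Seth} to treat finite-range exclusion with constant rates. There the flux is a multiple of $\rho(1-\rho)$, exactly as for TASEP.

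If the jump rates depend on the surrounding configuration (\emph{speed change}), then in general there is no exact solution and no monotone coupling, and the flux is a polynomial of higher degree. The closest earlier work is \cite{QV13}. Extending the resolvent method of \cite{LQSY} to general local rates with Bernoulli invariant measures, Quastel and Valk\'o proved that $J''(\rho)\ne0$ implies
\begin{equation}\label{QV}
c\,\lambda^{-1/4}\le\lambda^2\int_0^\infty e^{-\lambda t}\,tD(t)\,dt\le C\lambda^{-1/2}
\end{equation}
for small $\lambda$. We are not aware of any improvement of these exponents for this class. Related progress concerns other regimes, such as weak asymmetry \cite{GJ} or reversible rates \cite{FGW,GYZ}.

\medskip
Our main result, Theorem \ref{thm:main}, shows that the exponent is $1/3$ throughout this class. It holds pointwise in time, and it allows the particles to be coupled to the links of a dynamical network.

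The proof resembles the averaging scheme developed by Barr\'e, Dobson, Ottobre and Zatorska \cite{BDOZ} for diffusions on fast networks in three respects. The true dynamics is compared with an effective one at the level of generators. The averaging error is estimated with its precise dependence on the number of particles. Derivatives of semigroups are bounded through commutators, with constants independent of the dimension.

Two difficulties have to be overcome. Firstly, our model has no small parameter. We therefore average repeatedly, treating the links and the positions of the particles inside a cell of length $\ell$ as fast variables and doubling $\ell$ at each step. If the fluxes of two dynamics agree to second order at $\rho$, each step costs only a logarithm (Theorem \ref{thm:av}). The doubling is modelled on the second order Boltzmann--Gibbs principle of \cite{GJ}, but it is applied to a bilinear form rather than to an observable.

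Secondly, TASEP has one parameter, which is used to match $J''(\rho)$. The values $J(\rho)$ and $J'(\rho)$ are then left unmatched. In the continuum they would be removed by a Galilean transformation. On the lattice there is no such transformation, and the mismatch is a real obstruction (Section \ref{sec:heur}). We construct two auxiliary dynamics which act as translations by a fraction of a lattice step, and we average over them (Theorem \ref{thm:shift}).

\medskip
Section \ref{sec:model} contains the model and the main result. In Section \ref{sec:main} we reduce the result to two estimates, which are proved in Sections \ref{sec:av} and \ref{sec:shift}. Some standard facts are collected in Appendix \ref{app}.

\section{Description of the model and statement of main results}\label{sec:model}
\subsection{Description of the model}
Each site $x\in\Z$ carries an occupation number $\eta_x\in\{0,1\}$ and a variable $a_x$ in a finite set $\Sigma$, which we think of as the state of the link $\{x,x+1\}$. We write $\omega=(\eta,a)$, and $\tau_x$ denotes translation of functions, so that $\tau_x\eta_0=\eta_x$. Fix a probability measure $\mu$ with full support on $\Sigma$. For $\sigma\in[0,1]$, let $\nu_\sigma$ be the product measure with $\eta_x\sim\mathrm{Bernoulli}(\sigma)$ and $a_x\sim\mu$. Taking for $\Sigma$ a single point gives the setting of \cite{QV13}.

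A \emph{local operator} with window $I$, a finite interval, is a real matrix $O_0$ indexed by the configurations on $I$ such that
\begin{itemize}
\item its row sums are zero;
\item $O_0(\omega,\omega')=0$ unless $\omega$ and $\omega'$ have the same number of particles.
\end{itemize}
It acts on functions of $\omega$ through the variables in $I$. We set $O_x=\tau_xO_0\tau_{-x}$ and $O=\sum_xO_x$, and we call $O$ \emph{Markov} if the off-diagonal entries of $O_0$ are non-negative. The \emph{current} and the \emph{flux} of $O$ are
\[
j_O:=O_0\Big(\sum_{y\in I}y\,\eta_y\Big),\qquad J_O(\sigma):=\nu_\sigma(j_O).
\]
The flux is a polynomial vanishing at $0$ and $1$.

Our lattice gas is the process generated by a Markov operator $L=\sum_xL_x$ of this form \cite{Lig}, and $J:=J_L$. The following examples satisfy Hypotheses \ref{H1} and \ref{H2} below.
\begin{itemize}
\item \emph{Speed change.} A particle at $x$ jumps to the empty site $x+1$ at rate $1+\beta(\eta_{x-1}+\eta_{x+2})$, with $\beta>-1/2$. This is a model of the type studied in \cite{KLS}. Its flux is $\sigma(1-\sigma)(1+2\beta\sigma)$.
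\item \emph{A dynamical network.} Let $\Sigma=\{0,1\}$, $\mu(1)=\alpha$, and $0<\varepsilon<1$. A particle at $x$ jumps to the empty site $x+1$ at rate $a_x$. The link $a_x$ is destroyed at rate $(1-\alpha)/\varepsilon$ and formed at rate $\alpha(\varepsilon^{-1}+\eta_x-\eta_{x+1})$. The flux is $\alpha\sigma(1-\sigma)$.
\end{itemize}

\subsection{Main result}
Fix $\rho\in(0,1)$, start the process from $\nu_\rho$, and set
\[
\chi:=\rho(1-\rho),\qquad v:=J'(\rho),\qquad\gamma:=-J''(\rho)/2 .
\]
The two-point function and the diffusivity are
\[
S(x,t):=\Cov\big(\eta_x(t),\eta_0(0)\big),\qquad D(t):=\frac1{\chi t}\sum_{x\in\Z}(x-vt)^2S(x,t).
\]

Formally, a density fluctuation $u$ has current $J(\rho)+vu-\gamma u^2+O(u^3)$. The constant does not affect $u$, the linear term is a change of frame, and the cubic term should be irrelevant on large scales. This suggests the \emph{effective dynamics} $\bar L$ in which particles perform TASEP at rate $|\gamma|$ in the direction $\operatorname{sign}\gamma$, while each link is independently resampled from $\mu$ at rate one. Its flux is $\gamma\sigma(1-\sigma)$. We shall use the theorem of Bal\'azs and Sepp\"al\"ainen \cite{BS}: for TASEP at any density $\rho\in(0,1)$, the diffusivity $\bar D$ satisfies
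\begin{equation}\label{BS}
C^{-1}t^{1/3}\le\bar D(t)\le Ct^{1/3}\qquad\text{for all large }t .
\end{equation}
The hypotheses in the next statement are listed in Section \ref{sec:set}.

\begin{theorem}\label{thm:main}
Let $L$ and $\rho$ satisfy Hypotheses \ref{H1}, \ref{H2} and \ref{H3}.
\begin{description}
\item[a)] There are an absolute constant $b$, and $t_0$ depending on $L$ and $\rho$, such that
\[
t^{1/3}(\log t)^{-b}\le D(t)\le t^{1/3}(\log t)^{b}\qquad\text{for all }t\ge t_0 .
\]
\item[b)] If, in addition, $J$ has degree two, then there is $C$ such that
\[
C^{-1}t^{1/3}\le D(t)\le Ct^{1/3}\qquad\text{for all }t\ge t_0 .
\]
\end{description}
\end{theorem}

\begin{Note}We comment on the scope of the theorem.
\begin{itemize}
\item Part a) replaces both exponents in \eqref{QV} by $1/3$, up to logarithms. It applies to the first example at every density other than a possible inflection point of the flux.
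\item Part b) applies to the second example for every $\varepsilon\in(0,1)$. It also applies to irreducible finite-range exclusion with non-zero drift, for which \cite{QV07,QV08} give the lower bound only for the Laplace transform.
\item The logarithms in a) are not expected to be present, and we have not removed them. We obtain no information on the scaling function of $S$, and we do not treat invariant measures that are not of product form.
\end{itemize}
\end{Note}

\subsection{Setting, notation and assumptions}\label{sec:set}
We call an operator $O$ as above \emph{balanced} if $\nu_\rho(Of)=0$ for every local function $f$. We write $\omega^{x,y}$ for $\omega$ with $\eta_x$ and $\eta_y$ exchanged.
\begin{enumerate}[label=\textbf{\textup{[H.\arabic*]}}]
\item\label{H1} $L$ is balanced, that is, $\nu_\rho$ is invariant.
\item\label{H2} There is a finite interval $I'$ with the following property. From any $\omega$ one can reach $\omega^{0,1}$, and any configuration differing from $\omega$ only in $a_0$, by transitions of operators $L_x$ whose windows lie in $I'$. Each transition may be used forwards or backwards.
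\item\label{H3} $J''(\rho)\neq0$.
\end{enumerate}

The proofs take place on the ring $\Z_N$, where $N$ is a large power of two. We write $\la f,g\ra=\nu_\rho(fg)$, with norm $\|\cdot\|$ and adjoint $*$. Constants $c,C$ do not depend on $N$, $t$ or $\lambda$. The letter $\Lambda$ stands for a quantity $C(\log N)^b$ with $b$ absolute. All of these may change from line to line.

Let $\nabla_xf(\omega)=f(\omega^{x,x+1})-f(\omega)$ and $\nabla'_xf=\mu_xf-f$, where $\mu_x$ integrates out $a_x$. For an interval $I$, set
\[
\cE_I(f):=\sum_{x:\,x,x+1\in I}\|\nabla_xf\|^2+\sum_{x\in I}\|\nabla_x'f\|^2,
\]
and
\[
\cE:=\cE_{\Z_N},\qquad\sn f^2:=\cE(f)+N^{-3}\|f\|_\infty^2 .
\]
Let $\Pi_I$ be the conditional expectation given the variables outside $I$ and the number of particles in $I$. The symmetric exclusion process on $I$ has spectral gap at least $c|I|^{-2}$, whatever the number of particles \cite{Q}. By tensorisation with the links,
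\begin{equation}\label{gap}
\|f-\Pi_If\|\le C|I|\,\cE_I(f)^{1/2}.
\end{equation}
A local operator whose window lies in $I$ annihilates $\Pi_If$. Both it and its adjoint commute with multiplication by $\Pi_If$.

For a local function $\varphi$ we write $\tilde\varphi(\sigma)=\nu_\sigma(\varphi)$. Appendix \ref{app} shows that for every balanced $O$ there is a local function $h$ such that
\begin{equation}\label{bal}
O_0^*1=\tau_1h-h,\qquad J_O(\sigma)=\sigma(1-\sigma)\,\tilde h'(\sigma).
\end{equation}
Moreover, $O$ is then balanced at every density and on every large ring. Its adjoint $O^*$ is balanced with flux $-J_O$, and is Markov if $O$ is. Finally, \ref{H1} and \ref{H2} give
\begin{equation}\label{coer}
\la f,-Lf\ra\ge c\,\cE(f),
\end{equation}
and the same bound holds for $\bar L$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
For a function $F$ on the ring, and the stationary process $\omega_s$, define
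\[
V_F(t):=\frac1N\,\E\Big(\int_0^tF(\omega_s)\,ds\Big)^2,\qquad K_F(\lambda):=\frac1N\la F,(\lambda-L)^{-1}F\ra .
\]
These are related by
\begin{equation}\label{VK}
\int_0^\infty e^{-\lambda t}V_F(t)\,dt=2\lambda^{-2}K_F(\lambda),\qquad\sup_{s\le t}V_F(s)\le Ct\,K_F(1/t).
\end{equation}
The identity is Fubini's theorem. The inequality is the usual martingale argument \cite{KV}. With $\lambda=1/t$ and $f=(\lambda-L)^{-1}F$, we have
\[
\int_0^sF(\omega_u)\,du=\lambda\int_0^sf(\omega_u)\,du+f(\omega_0)-f(\omega_s)+\mathcal M_s,
\]
where $\E\mathcal M_s^2=2s\la f,-Lf\ra$. It remains to note that $\lambda\|f\|^2+\la f,-Lf\ra=NK_F(\lambda)$.

We split the current into its quadratic part and a remainder:
\[
w:=(\eta_0-\rho)(\eta_1-\rho),\qquad r:=j_L-J(\rho)-v(\eta_0-\rho)+\gamma w .
\]
Then $\tilde r(\sigma)=O(|\sigma-\rho|^3)$, and $\tilde r\equiv0$ in case b). Set $W=\sum_x\tau_xw$ and $\cR=\sum_x\tau_xr$. Write $V=V_W$ and $K=K_W$, and let $\bar V,\bar K$ be the same quantities for $\bar L$. We need to show that, for $N^{-1/2}\le\lambda\le1$,
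\begin{equation}\label{E1}
K_{\cR}(\lambda)\le\Lambda
\end{equation}
and
\begin{equation}\label{E2}
\Lambda^{-1}\big(1+\bar K(\lambda)\big)\le1+K(\lambda)\le\Lambda\big(1+\bar K(\lambda)\big),
\end{equation}
with $\Lambda$ a constant in case b). These estimates are proved in Sections \ref{sec:av} and \ref{sec:shift} respectively. We now deduce the theorem from them.

\emph{Step 1: from $D$ to $V$.} Let $\mathcal Q_t$ be the total displacement of all particles on the ring up to time $t$. By Appendix \ref{app}, for $1\le t\le N^{3/4}$,
\begin{equation}\label{GK}
\chi tD(t)=\frac1N\Var\Big(\mathcal Q_t-vt\sum_x\eta_x\Big)+O(1).
\end{equation}
Now $\mathcal Q_t-\int_0^t\sum_x\tau_xj_L(\omega_s)\,ds$ is a martingale with variance at most $CNt$, and $\sum_x\eta_x$ is conserved. The centred variable in \eqref{GK} is therefore this martingale plus $\int_0^t(\cR-\gamma W)(\omega_s)\,ds$. By the triangle inequality,
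\begin{equation}\label{DV}
\Big|\sqrt{\chi tD(t)}-|\gamma|\sqrt{V(t)}\Big|\le C\sqrt t+\sqrt{V_{\cR}(t)} .
\end{equation}

\emph{Step 2: the effective dynamics.} For $\bar L$ the remainder $r$ is a multiple of $\eta_0-\eta_1$, so $\cR=0$. By \eqref{BS} and \eqref{DV}, $\bar V(t)$ is of order $t^{4/3}$ for $C\le t\le N^{3/4}$. Also $\bar V(t)\le Ct^2$ for all $t$. The identity in \eqref{VK} then gives
\begin{equation}\label{Kbar}
c\lambda^{-1/3}\le\bar K(\lambda)\le C\lambda^{-1/3}\qquad\text{for }N^{-1/2}\le\lambda\le c .
\end{equation}

\emph{Step 3: pointwise bounds.} Let $t$ be large, and choose $N\in[t^3,2t^3)$. By \eqref{E2}, \eqref{Kbar} and \eqref{VK}, there is a quantity $\Lambda_1\ge1$ of the form $\Lambda$ such that
\[
K(\lambda)\ge\Lambda_1^{-1}\lambda^{-1/3}\quad\text{for }t^{-3/2}\le\lambda\le t^{-1},\qquad\sup_{s\le t}V(s)\le\Lambda_1t^{4/3}.
\]
By stationarity $\sqrt V$ is subadditive. Hence $V(s)\le2(s/t)^2V(t)+2\Lambda_1t^{4/3}$ for every $s\geq0$. Taking Laplace transforms,
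\[
\Lambda_1^{-1}\lambda^{-1/3}\le K(\lambda)\le\frac{2V(t)}{\lambda t^2}+\Lambda_1t^{4/3}\lambda .
\]
For $\lambda=(2\Lambda_1^2)^{-3/4}/t$, which lies in the allowed range, the last term is half of the left-hand side. Therefore
\[
\frac{t^{4/3}}{6\Lambda_1^2}\le V(t)\le\Lambda_1t^{4/3}.
\]
By \eqref{E1} and \eqref{VK}, the right-hand side of \eqref{DV} is at most $\Lambda\sqrt t$. Since $\gamma\ne0$ and $\log N\le4\log t$, both parts of the theorem follow. \qed

\section{The averaging estimates: proof of \eqref{E1}}\label{sec:av}
The main result of this section says that a balanced operator is dominated by the Dirichlet form as soon as its flux is flat enough at $\rho$.

\begin{theorem}\label{thm:av}
Let $O$ be balanced. Suppose that the window of $O_0$ and the support of the function $h$ in \eqref{bal} lie in an interval of $R\le N/8$ sites, and let $B=\|O_0\|+\|h\|_\infty$. Then, with $C$ independent of $O$:
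\begin{description}
\item[i)] if $J_O\equiv0$, then $|\la g,Of\ra|\le CR^3B\,\cE(g)^{1/2}\cE(f)^{1/2}$;
\item[ii)] if $J_O(\sigma)=O(|\sigma-\rho|^3)$, then $|\la g,Of\ra|\le CR^6B(\log N)^3\,\sn g\sn f$.
\end{description}
\end{theorem}

Part i) is a sector condition of the kind known for mean-zero exclusion processes \cite{Var,Kom}. Part ii) is what allows us to compare dynamics with different fluxes.

We also need three lemmata, whose proofs are postponed to Section \ref{sec:lem}. The first gives the size of an observable after averaging over a cell.

\begin{lemma}\label{lem:cell}
Let $\varphi$ depend on $R$ sites of an interval $I$ of length $\ell$, and set $u=\ell^{-1}\sum_{x\in I}(\eta_x-\rho)$. If $\tilde\varphi\equiv0$, then $\Pi_I\varphi=0$. If $\tilde\varphi(\sigma)=O(|\sigma-\rho|^k)$ with $k\geq1$, then
\[
|\Pi_I\varphi|\le2\|\varphi\|_\infty\Big(20R\big(|u|+\sqrt{R/\ell}\,\big)\Big)^k .
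\]
\end{lemma}

\begin{lemma}\label{lem:obs}
Let $\varphi$ be a local function and $F=\sum_x\tau_x\varphi$. If $\tilde\varphi\equiv0$, then $|\la F,f\ra|\le C\sqrt N\,\cE(f)^{1/2}$. If $\tilde\varphi(\sigma)=O(|\sigma-\rho|^3)$, then
\[
|\la F,f\ra|\le C\sqrt N\Big(\log N\;\cE(f)^{1/2}+N^{-1}\|f\|\Big).
\]
\end{lemma}

Lemma \ref{lem:obs} implies \eqref{E1}. Indeed, for $f=(\lambda-L)^{-1}\cR$ we have $\la\cR,f\ra=NK_{\cR}$. By \eqref{coer}, $c\,\cE(f)+\lambda\|f\|^2\le NK_{\cR}$. Hence $K_{\cR}\le C(\log N)^2$ for $\lambda\ge N^{-1/2}$, and $K_{\cR}\le C$ in case b).

The third lemma is the counterpart of the dimension-free derivative estimates of \cite{BDOZ}.

\begin{lemma}\label{lem:der}
Let $M$ and $O$ be balanced, with $M$ Markov. For $s\in[0,1]$,
\[
\cE(e^{sM}f)\le C\,\cE(f),\qquad|\la g,[e^{sM},O]f\ra|\le C\,\cE(g)^{1/2}\cE(f)^{1/2}.
\]
The constant is uniform over bounded sets of operators with a given window.
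\end{lemma}

\subsection{Heuristics: the cost of one averaging step}\label{sec:heur}
This subsection is only motivation. By \eqref{bal}, once $g$ has been averaged over a neighbourhood of $x$, the operator $O_x$ acts as multiplication by $\tau_{x+1}h-\tau_xh$. If the average did not depend on $x$, the sum over $x$ would telescope to zero. Passing from cells of length $\ell$ to cells of length $2\ell$ uses \eqref{gap} once for $f$ and once for $g$. It therefore costs $\ell^2$ times the size of the averaged $h$. When $J_O$ vanishes to third order, $\tilde h-\tilde h(\rho)$ vanishes to fourth order, so this size is about $(\ell^{-1/2})^4$. The two powers of $\ell$ cancel.

One cannot simply allow a constant term in $J_O$. Consider the twist function $f=\exp(2\pi i\sum_x\phi(x)\eta_x)$ of Lieb, Schultz and Mattis \cite{LSM}, where $\phi$ rises from $0$ to $1$ over $\ell$ sites. It has $\cE(f)\approx1/\ell$, whereas $Of\approx2\pi iJ_O(\rho)f$. So there are slowly relaxing functions that oscillate at a frequency of order one. Section \ref{sec:shift} removes such oscillations by a time average.

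\subsection{Proof of Theorem \ref{thm:av}}
We may assume that the interval in the statement is $[0,R)$. Subtracting a constant from $h$, we may also assume $\tilde h(\rho)=0$. By \eqref{bal}, $\tilde h\equiv0$ in case i), and $\tilde h(\sigma)=O(|\sigma-\rho|^4)$ in case ii).

Let $\ell_0\in[R,2R)$ be a power of two. For dyadic $\ell\in[\ell_0,N/2]$ and $i\in\Z_{N/\ell}$, define
\[
B_i^\ell=[i\ell,(i+1)\ell),\qquad I_i^\ell=B_i^\ell\cup B_{i+1}^\ell,\qquad g_i^\ell=\Pi_{I_i^\ell}\,g,\qquad H_i^\ell=\Pi_{B_i^\ell}\,\tau_{i\ell}h .
\]
Set
\[
\mathcal B_\ell:=\sum_i\la g_i^\ell\,(H_{i+1}^\ell-H_i^\ell),f\ra .
\]
For $\ell=N/2$ the function $g_i^\ell$ does not depend on $i$, so $\mathcal B_{N/2}=0$.

We shall use the following identity twice. Suppose that $k_i$ depends only on the variables in $B_i^\ell$ and that $\Pi_{B_i^\ell}k_i=0$. Both $g_{i-1}^\ell$ and $g_i^\ell$ are fixed by $\Pi_{B^\ell_i}$, so summation by parts gives
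\begin{equation}\label{sbp}
\sum_i\la g_i^\ell(k_{i+1}-k_i),f\ra=\sum_i\big\la(g_{i-1}^\ell-g_i^\ell)\,k_i,\;f-\Pi_{B_i^\ell}f\big\ra .
\end{equation}

\emph{Step 1: the first scale.} Let $\ell=\ell_0$ and $x\in B_i^\ell$. The window of $O_x$ lies in $I_i^\ell$, so $O_x^*g_i^\ell=g_i^\ell\,O_x^*1$. Therefore
\[
\la g,O_xf\ra=\big\la g-g_i^\ell,\,O_x(f-\Pi_{I_i^\ell}f)\big\ra+\big\la g_i^\ell(\tau_{x+1}h-\tau_xh),f\big\ra .
\]
By \eqref{gap}, the first terms add up to at most $CR^3B\,\cE(g)^{1/2}\cE(f)^{1/2}$ in absolute value. The second terms add up to $\sum_i\la g_i^\ell(\tau_{(i+1)\ell}h-\tau_{i\ell}h),f\ra$. Apply \eqref{sbp} with $k_i=\tau_{i\ell}h-H_i^\ell$, and then \eqref{gap}. This yields
\[
|\la g,Of\ra-\mathcal B_{\ell_0}|\le CR^3B\,\cE(g)^{1/2}\cE(f)^{1/2}.
\]
In case i), Lemma \ref{lem:cell} gives $H_i^\ell=0$, and the proof is finished.

\emph{Step 2: from $\ell$ to $2\ell$.} Let $i'=\lfloor i/2\rfloor$, so that $I_i^\ell\subset I_{i'}^{2\ell}$. The function $g_i^\ell-g_{i'}^{2\ell}$ is fixed by $\Pi_{I_i^\ell}$, while $\Pi_{I_i^\ell}(H_{i+1}^\ell-H_i^\ell)=0$ by symmetry. Hence replacing $g_i^\ell$ by $g_{i'}^{2\ell}$ in $\mathcal B_\ell$ produces the error
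\[
\sum_i\big\la(g_i^\ell-g_{i'}^{2\ell})(H_{i+1}^\ell-H_i^\ell),\;f-\Pi_{I_i^\ell}f\big\ra .
\]
After this replacement the sum becomes $\sum_n\la g_n^{2\ell}(H_{2n+2}^\ell-H_{2n}^\ell),f\ra$. Its difference from $\mathcal B_{2\ell}$ is given by \eqref{sbp} at scale $2\ell$, with $k_n=H_{2n}^\ell-H_n^{2\ell}$.

Thus $\mathcal B_\ell-\mathcal B_{2\ell}$ is a sum of at most $2N/\ell$ terms $\la Gk,F\ra$. In each of them $k$ is a difference of two functions $H$ of scale $\ell$ or $2\ell$. By \eqref{gap},
\[
\|G\|\le C\ell\,\cE_I(g)^{1/2},\qquad\|F\|\le C\ell\,\cE_I(f)^{1/2},
\]
for an interval $I$ depending on the term, and each site lies in a bounded number of these intervals. Also $\|G\|_\infty\le2\|g\|_\infty$ and $\|F\|_\infty\le2\|f\|_\infty$.

\emph{Step 3: summing over scales.} By Hoeffding's inequality, in a cell of length $\ell$ we have $|u|\le(5\ell^{-1}\log N)^{1/2}$ except with probability $2N^{-10}$. By Lemma \ref{lem:cell}, each $k$ therefore satisfies
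\[
|k|\le CR^6B(\log N)^2\ell^{-2}
\]
except with probability $4N^{-10}$. Moreover $|k|\le CB$ everywhere. The Cauchy--Schwarz inequality gives
\[
|\mathcal B_\ell-\mathcal B_{2\ell}|\le CR^6B(\log N)^2\,\cE(g)^{1/2}\cE(f)^{1/2}+CBN^{-9}\|g\|_\infty\|f\|_\infty .
\]
There are at most $\log_2N$ scales, and ii) follows. \qed

\subsection{Proof of Lemmata \ref{lem:cell}, \ref{lem:obs} and \ref{lem:der}}\label{sec:lem}
\begin{proof}[Proof of Lemma \ref{lem:cell}]
Integrate out the links, and expand $\varphi$ in the monomials $\prod_{x\in A}(\eta_x-\rho)$. The coefficient of such a monomial is the mean of an $|A|$-fold difference of $\varphi$, so it is at most $2^{|A|}\|\varphi\|_\infty$ in absolute value. Let $c_q$ be the sum of the coefficients with $|A|=q$. Then $|c_q|\le(2R)^q\|\varphi\|_\infty$, and
\[
\tilde\varphi(\sigma)=\sum_{q\le R}c_q(\sigma-\rho)^q,\qquad\Pi_I\varphi=\sum_{q\le R}c_q\binom\ell q^{-1}e_q ,
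\]
where $e_q$ is the coefficient of $z^q$ in $\prod_{x\in I}(1+z(\eta_x-\rho))$. This proves the first claim.

Since $|1+\zeta|\le\exp(\operatorname{Re}\zeta+|\zeta|^2/2)$, the product has modulus at most $\exp(\ell|u||z|+\ell|z|^2/2)$. Set $\delta=|u|+\sqrt{R/\ell}$. Cauchy's estimate on the circle $|z|=q/(\ell\delta)$ gives $|e_q|\le(5\ell\delta/q)^q$ for $1\le q\le R$. As $\binom\ell q\ge(\ell/q)^q$, we obtain
\[
|\Pi_I\varphi|\le\|\varphi\|_\infty\sum_{q\ge k}(10R\delta)^q .
\]
This suffices if $20R\delta\le1$. Otherwise we use $|\Pi_I\varphi|\le\|\varphi\|_\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:obs}]
We may assume that $\varphi$ is supported in $[0,\ell_0)$, with $\ell_0$ dyadic. Let $\varphi_x^\ell=\Pi_{[x,x+\ell)}\tau_x\varphi$. By \eqref{gap},
\[
\Big|\sum_x\la\tau_x\varphi-\varphi_x^{\ell_0},f\ra\Big|\le C\sqrt N\,\cE(f)^{1/2}.
\]
This proves the first claim, because in that case $\varphi_x^{\ell_0}=0$.

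In the second case Lemma \ref{lem:cell} gives $\|\varphi_x^\ell\|\le C\ell^{-3/2}$. The function $\varphi_x^\ell-\varphi_x^{2\ell}$ is annihilated by $\Pi_{[x,x+2\ell)}$, so
\[
\Big|\sum_x\la\varphi_x^\ell-\varphi_x^{2\ell},f\ra\Big|\le C\ell^{-1/2}\sum_x\cE_{[x,x+2\ell)}(f)^{1/2}\le C\sqrt N\,\cE(f)^{1/2}.
\]
Sum over dyadic $\ell<N$, and use $\|\sum_x\varphi_x^N\|\le CN^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:der}]
Let $f_s=e^{sM}f$, and let $\partial$ be $\nabla_x$ or $\nabla'_x$. Since $\la g,Mg\ra\le0$ for every $g$,
\[
\frac d{ds}\|\partial f_s\|^2=2\la\partial f_s,M\partial f_s\ra+2\la\partial f_s,[\partial,M]f_s\ra\le2\|\partial f_s\|\,\|[\partial,M]f_s\| .
\]
The commutator $[\partial,M]$ is a bounded local operator whose window $I\ni x,x+1$ has bounded length. It annihilates $\Pi_If_s$, so by \eqref{gap} the right-hand side is at most $C\cE_I(f_s)$. Summing over $x$ and applying Gronwall's inequality gives the first bound.

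Next, $[M,O]$ is the sum of the translates of the local operator $\sum_y[M_0,O_y]$, in which only finitely many terms are non-zero. It is balanced because $M$ and $O$ are. Its flux is
\[
\sum_y\nu_\sigma\big(M_0\,\tau_yj_O-O_y\,j_M\big)=\nu_\sigma(Mj_O)-\nu_\sigma(Oj_M)=0 .
\]
So Theorem \ref{thm:av} i) applies to $[M,O]$. Now write
\[
[e^{sM},O]=\int_0^se^{uM}[M,O]\,e^{(s-u)M}\,du,
\]
and use the first bound for $M$ and for $M^*$. Uniformity follows because the balanced operators with a given window form a finite-dimensional space.
\end{proof}

\section{The affine part of the flux: proof of \eqref{E2}}\label{sec:shift}
Throughout this section, $f$ and $g$ are invariant under rotations of the ring. All operators to which we apply the following definition commute with rotations. We say that an operator $O$ is \emph{controlled} if
\[
|\la g,Of\ra|\le\Lambda\,\sn g\sn f
\]
for all such $f$ and $g$. Let $M$ be balanced and Markov, and let $s\in[0,1]$. Then $e^{sM}$ and its adjoint contract the supremum norm. By Lemma \ref{lem:der}, a controlled operator therefore remains controlled after multiplication by $e^{sM}$ on either side.

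\begin{theorem}\label{thm:shift}
There are balanced Markov operators $M_1,M_2$, independent of $N$, such that
\[
J_{M_1}(\sigma)=\sigma+O(|\sigma-\rho|^3),\qquad J_{M_2}(\sigma)=\sigma-1+O(|\sigma-\rho|^3),
\]
and such that $e^{M_1}-1$ and $e^{M_2}-1$ are controlled.
\end{theorem}

The reason is that a rotation by one site does nothing to $f$, yet it can be viewed as moving every particle to the right (flux $\sigma$) or every hole to the right (flux $\sigma-1$). We first show how the theorem gives \eqref{E2}.

\subsection{Proof of \eqref{E2}}
By the choice of $\gamma$, the flux of $L-\bar L$ has zero second derivative at $\rho$. Hence there are real $\alpha_1,\alpha_2$ such that
\[
O:=L-\bar L-\alpha_1M_1-\alpha_2M_2
\]
has flux $O(|\sigma-\rho|^3)$. By Theorem \ref{thm:av} ii), $O$ is controlled. Define
\[
\Phi_n:=\int_0^1e^{sM_n}\,ds\quad(n=1,2),\qquad\Phi:=\Phi_1\Phi_2 .
\]
Since $M_n\Phi_n=e^{M_n}-1$, we have
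\begin{align*}
L\Phi-\Phi\bar L={}&[\bar L,\Phi_1]\Phi_2+\Phi_1[\bar L,\Phi_2]+O\Phi+\alpha_1(e^{M_1}-1)\Phi_2\\
&+\alpha_2[M_2,\Phi_1]\Phi_2+\alpha_2\Phi_1(e^{M_2}-1).
\end{align*}
By Lemma \ref{lem:der} and Theorem \ref{thm:shift}, every term is controlled. So $L\Phi-\Phi\bar L$ is controlled.

We also need that $\Phi$ has little effect on $W$. We have $\Phi_n-1=M_n\int_0^1(1-s)e^{sM_n}ds$. Moreover $M_n^*W=\sum_x\tau_x(M_n^*w)$, and the local function $M_n^*w$ has mean zero at every density. Lemmata \ref{lem:obs} and \ref{lem:der} give
\[
|\la W,(\Phi_n-1)f\ra|\le C\sqrt N\,\cE(f)^{1/2},
\]
and the same for $\Phi_n^*$. Writing $\Phi-1=(\Phi_1-1)\Phi_2+(\Phi_2-1)$, and similarly for $\Phi^*$, we get
\begin{equation}\label{PhiW}
|\la W,(\Phi-1)f\ra|+|\la W,(\Phi^*-1)f\ra|\le C\sqrt N\,\cE(f)^{1/2}.
\end{equation}

Now take $f=(\lambda-\bar L)^{-1}W$ and $g=(\lambda-L^*)^{-1}W$. Then $\la W,f\ra=N\bar K$ and $\la W,g\ra=NK$. Both functions are bounded by $N/\lambda\le N^{3/2}$, so \eqref{coer} gives
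\[
\sn f^2\le CN(1+\bar K),\qquad\sn g^2\le CN(1+K).
\]
Furthermore,
\begin{align*}
\la W,\Phi f\ra-\la W,\Phi^*g\ra&=\la g,(\lambda-L)\Phi f\ra-\la g,\Phi(\lambda-\bar L)f\ra\\
&=-\la g,(L\Phi-\Phi\bar L)f\ra .
\end{align*}
Together with \eqref{PhiW}, this yields
\[
|\bar K-K|\le\Lambda\,(1+K)^{1/2}(1+\bar K)^{1/2}.
\]
Dividing by $(1+K)^{1/2}(1+\bar K)^{1/2}$ shows that the ratio of $1+K$ and $1+\bar K$ lies between $(1+\Lambda)^{-2}$ and $(1+\Lambda)^2$. This is \eqref{E2}.

In case b) we have $J(\sigma)=\gamma\sigma(1-\sigma)$, so $L-\bar L$ has zero flux. We then take $\Phi=1$ and use Theorem \ref{thm:av} i), which gives a constant $\Lambda$. This last case is a comparison of the type used in \cite{Seth,QV07}. \qed

\subsection{Proof of Theorem \ref{thm:shift}}
We connect the identity to a rotation by an explicit family of Markov kernels.

Let $y_k$ be the positions of the holes of $\eta$, labelled cyclically, and let $n_k=y_k-y_{k-1}-1$. For $p\in[0,1]$, let $\xi_k$ be independent with $\mathbb P(\xi_k\ge i)=p^i$ for $i\geq0$. The kernel $T_p$ moves each hole from $y_k$ to
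\[
y_k'=y_k-d_k,\qquad d_k=\min(n_k,\xi_k).
\]
It leaves the links unchanged, and does nothing if there is no hole. This is one step of TASEP with sequential update, see \cite{RSSS}. Clearly $T_0=1$, while $T_1$ rotates $\eta$ by one site.

For $i\ge1$, let $A_i$ be the Markov operator that replaces each pattern $1^i0$ by $01^i$ at rate one. It is balanced, with $h=\eta_0\cdots\eta_{i-1}$ in \eqref{bal}, and
\[
J_{A_i}(\sigma)=i\sigma^i(1-\sigma).
\]
On the ring, set $A(p)=\sum_{i=1}^{N-1}p^{i-1}A_i$. Let $R_N$ be the smallest integer with $\rho^{R_N}\le N^{-20}$, so that $R_N\le C\log N$.

\begin{lemma}\label{lem:T}
For $p\in[0,1)$, the kernel $T_p$ preserves $\nu_\rho$, and
\begin{align}
\sn{T_p^*g}&\le\Lambda\,\sn g,\label{T1}\\
\big|\la g,(\partial_pT_p-T_pA(p))f\ra\big|&\le\Lambda(1-p)^{-1/2}\,\sn g\sn f .\label{T2}
\end{align}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:shift}]
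\emph{Step 1: construction of $M_1$.} For $c\in\R^3$, write
\[
c\cdot A=\sum_{q=1}^3c_qA_q,\qquad G(c)=\sum_{q=1}^3\big(c_q^+A_q+c_q^-A_q^*\big).
\]
The operator $G(c)$ is balanced and Markov. It differs from $c\cdot A$ by a combination of the operators $A_q+A_q^*$, which have zero flux.

The functions $J_{A_q}(\sigma)/(\sigma(1-\sigma))=q\sigma^{q-1}$, $q=1,2,3$, span the polynomials of degree at most two. So for each $i$ there is a unique $c^i\in\R^3$ such that $A_i-c^i\cdot A$ has flux $O(|\sigma-\rho|^3)$, and $|c^i|\le Ci^3\rho^i$. Define
\[
c(p)=\sum_{i\ge1}\frac{1-p^i}{i}\,c^i,\qquad G_p=G(c(p)),\qquad M_1=G_0 .
\]
Then $G_1=0$. Since $\sum_iJ_{A_i}(\sigma)/i=\sigma$, the flux of $M_1$ is as required.

\emph{Step 2: $A(p)+\dot G_p$ is controlled, uniformly in $p$.} The map $p\mapsto G_p$ is Lipschitz. For almost every $p$, its derivative $\dot G_p$ equals $-\sum_ip^{i-1}c^i\cdot A$ plus a bounded combination of the $A_q+A_q^*$. That combination is controlled by Theorem \ref{thm:av} i).

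For $i\le R_N$, Theorem \ref{thm:av} ii) applies to $A_i-c^i\cdot A$, with $R\le R_N+1$ and $B\le C$. The sum of these $R_N$ operators, with weights $p^{i-1}$, is therefore controlled. For $i>R_N$, we use the bounds
\[
|\la g,A_if\ra|\le2N\rho^i\|g\|_\infty\|f\|_\infty,\qquad|c^i|\le Ci^3\rho^i .
\]
They show that the remaining terms contribute at most $CN^{-3}\|g\|_\infty\|f\|_\infty$.

\emph{Step 3: interpolation.} By Duhamel's formula, for almost every $p$,
\begin{align*}
\partial_p\big(T_pe^{G_p}\big)={}&\big(\partial_pT_p-T_pA(p)\big)e^{G_p}+T_p\big(A(p)+\dot G_p\big)e^{G_p}\\
&+T_p\int_0^1[e^{sG_p},\dot G_p]\,e^{(1-s)G_p}\,ds .
\end{align*}
We bound the first term by \eqref{T2}, the second by \eqref{T1} and Step 2, and the third by \eqref{T1} and Lemma \ref{lem:der}. As $(1-p)^{-1/2}$ is integrable on $[0,1]$, it follows that $T_1-e^{M_1}$ is controlled.

Since $f$ is rotation invariant, $T_1f=Uf$, where $U$ rotates only the links, in the opposite direction. Let $P$ integrate out all the links. Then $U-1=(1-P)(U-1)(1-P)$, and $\|(1-P)f\|^2\le\cE(f)$ by the Efron--Stein inequality. Hence $T_1-1$ is controlled, and so is $e^{M_1}-1$.

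\emph{Step 4: construction of $M_2$.} Carry out Steps 1--3 at density $1-\rho$, and conjugate the resulting operator by $\eta\mapsto1-\eta$. This map exchanges $\nu_{1-\rho}$ and $\nu_\rho$, preserves the seminorms, and turns a flux $J(\sigma)$ into $-J(1-\sigma)$. It therefore gives the required $M_2$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:T}}
\emph{Step 1: the adjoint.} The transition from $\eta$ to $\eta'$ has probability
\[
\prod_kp^{d_k}(1-p)^{\mathbf 1(d_k<n_k)}
\]
if the holes interlace, $y_{k-1}<y_k'\le y_k$, and probability zero otherwise. Set $n_k'=y_k'-y_{k-1}'-1$. Then
\[
m_k:=n_k-d_k=n_k'-d_{k-1},
\]
so the product also equals $\prod_kp^{d_k}(1-p)^{\mathbf 1(d_k<n'_{k+1})}$. Hence $T_p$ is doubly stochastic on configurations with a given number of particles, and $T_p^*$ is the mirror image of $T_p$.

In particular, let $\omega\sim\nu_\rho$ and let $\omega'$ be obtained from it by $T_p$. Then $\omega'\sim\nu_\rho$. Given $\omega'$, the $d_k$ are independent, and $d_k$ has the law of $\min(n'_{k+1},\xi_k)$.

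Call a configuration \emph{good} if it has no run of $R_N$ consecutive particles. This fails with probability at most $N^{-19}$. We shall also use the following consequence of \eqref{gap}: if $\pi$ is a fixed permutation of the occupation numbers in an interval $I$, then
\begin{equation}\label{perm}
\|g\circ\pi-g\|\le2\|g-\Pi_Ig\|\le C|I|\,\cE_I(g)^{1/2}.
\end{equation}

\emph{Step 2: proof of \eqref{T1}.} The kernel $T_p^*$ contracts $\|\cdot\|$ and $\|\cdot\|_\infty$, and it commutes with $\nabla'_x$. It remains to treat $\nabla_x$.

Under $T_p^*$ the hole at $y_k$ moves to $\min(y_k+\xi_k,\,y_{k+1}-1)$. If $\eta_x\neq\eta_{x+1}$, exchanging them moves one hole, say the $k$-th, by one site. Apply $T_p^*$ to $\omega$ and to $\omega^{x,x+1}$ with the same variables $\xi$. Only the final positions of holes $k-1$ and $k$ can differ, each by at most one site and in the same direction.

If $\omega$ is good, the two outputs thus differ by at most two nearest-neighbour exchanges in $I_x=[x-R_N-3,x+R_N+3]$. There are at most $CR_N^2$ such permutations, and the first output has law $\nu_\rho$. Jensen's inequality and \eqref{perm} give
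\[
\|\nabla_xT_p^*g\|^2\le CR_N^4\,\cE_{I_x}(g)+4N^{-19}\|g\|_\infty^2 .
\]
Summing over $x$ proves \eqref{T1}.

\emph{Step 3: the derivative in $p$.} As a function of $p$, the law of $d=\min(n,\xi)$ solves the forward equation of the chain that jumps from $d$ to $d+i$ at rate $\kappa_i(n-d)$, where
\[
\kappa_i(m)=p^{i-1}\Big(\mathbf 1(i<m)+\frac{\mathbf 1(i=m)}{1-p}\Big),\qquad i\ge1 .
\]
Indeed, for $d<s\le n$ the total rate from $d$ into $\{s,\dots,n\}$ is $p^{s-d-1}/(1-p)$. The probability flow into this set is therefore
\[
\sum_{d<s}p^d(1-p)\,\frac{p^{s-d-1}}{1-p}=sp^{s-1}=\partial_p\,\mathbb P(d\ge s).
\]
For $i\le n_k'$, let $\Delta_{k,i}f$ be the change in $f(\omega')$ when the $k$-th hole of $\omega'$ is moved $i$ sites to the left. Then
\[
\la g,\partial_pT_pf\ra=\E\Big[g(\omega)\sum_kZ_k\Big],\qquad Z_k:=\sum_{i=1}^{n_k'}\kappa_i(m_k)\,\Delta_{k,i}f .
\]
By Step 1, the $m_k$ are independent given $\omega'$. For $1\le i\le n'_k$,
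\[
\mathbb P(m_k>i\mid\omega')=1-p^{n_k'-i},\qquad\mathbb P(m_k=i\mid\omega')=(1-p)\,p^{n_k'-i}.
\]
Consequently
\[
\E[\kappa_i(m_k)\mid\omega']=p^{i-1},\qquad\E[\kappa_i(m_k)^2\mid\omega']\le\frac2{1-p}.
\]
The first identity gives $\E[\sum_kZ_k\mid\omega']=A(p)f(\omega')$. Hence
\begin{equation}\label{cov}
\la g,(\partial_pT_p-T_pA(p))f\ra=\E\Cov\Big(g(\omega),\sum_kZ_k\,\Big|\,\omega'\Big).
\end{equation}

\emph{Step 4: proof of \eqref{T2}.} We bound the two conditional variances. By conditional independence and the Cauchy--Schwarz inequality,
\[
\Var\Big(\sum_kZ_k\,\Big|\,\omega'\Big)\le\frac2{1-p}\sum_kn_k'\sum_{i\le n_k'}(\Delta_{k,i}f)^2 .
\]
If $\omega'$ is good, the double sum is at most $R_N\sum_x\sum_{1\le i\le R_N}\big(f((\omega')^{x,x-i})-f(\omega')\big)^2$. In any case it is at most $4N^2\|f\|_\infty^2$. By \eqref{perm}, the expectation of this conditional variance is at most $\Lambda(1-p)^{-1}\sn f^2$.

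For $g$ we use the Efron--Stein inequality: the variance of a function of independent variables is at most half the sum of the mean squared changes caused by resampling one variable at a time. Resampling $d_k$ moves one hole of $\omega$ inside $[y_k',y_{k+1}')$, an interval that contains no other hole of $\omega$. If $\omega'$ is good, this is an exchange of two sites at distance at most $R_N$. Therefore
\begin{align*}
\E\Var\big(g(\omega)\mid\omega'\big)&\le\sum_x\sum_{|i|\le R_N}\E\big(g(\omega^{x,x+i})-g(\omega)\big)^2+CN^{-18}\|g\|_\infty^2\\
&\le\Lambda\,\sn g^2 .
\end{align*}
Applying the Cauchy--Schwarz inequality to \eqref{cov} proves \eqref{T2}. \qed

\appendix
\section{Standard facts on stationary lattice gases}\label{app}
The following facts are classical, see \cite{Spohn,QV13}. We include the arguments because our configurations also contain links.

\emph{Proof of \eqref{bal}.} Let $\psi=O_0^*1$. Since $O_0$ conserves the number of particles, its adjoint does not depend on the density. Balance means that $\sum_x\nu_\rho(f\,\tau_x\psi)=0$ for every local $f$. Expand $\psi$, which has mean zero, in products of single-site orthonormal functions. Balance says that the coefficients sum to zero over each translation class, and this is equivalent to $\psi=\tau_1h-h$ with $h$ local.

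Consequently $O$ is balanced at every density, and $\sum_x\tau_x\psi=0$ on large rings. The adjoint $O^*$ is then the sum of the translates of the local operator $O_0^*-\psi$, which is Markov if $O_0$ is. With $X=\sum_yy\,\eta_y$, summed over a large interval,
\[
J_O(\sigma)=\nu_\sigma(\psi X)=\sum_y\Cov_\sigma(h,\eta_y)=\sigma(1-\sigma)\,\tilde h'(\sigma).
\]
The flux of $O^*$ is $\nu_\sigma(O_0^*X-\psi X)=-J_O(\sigma)$.

\emph{Proof of \eqref{coer}.} By invariance, $\la f,-Lf\ra$ is half the sum, over all transitions, of the mean of the rate times the squared increment of $f$. By \ref{H2}, each increment in $\cE(f)$ is a sum of boundedly many increments along nearby transitions. The configurations involved have comparable weights, and the Cauchy--Schwarz inequality gives \eqref{coer}.

\emph{Proof of \eqref{GK}.} Let $Q_x$ be the net number of particles crossing the bond $(x,x+1)$ up to time $t$, and let $Y_x=Q_x-vt\,\eta_x(t)$. In the graphical construction \cite{Lig}, for $n\ge Ct$ and outside an event of probability $Ce^{-cn}$, the variables $Q_x$ and $\eta_x(t)$ are determined by the clocks and the initial data within distance $n$ of $x$. Their moments grow at most polynomially in $t$. All the covariances below therefore decay exponentially beyond distance $Ct$.

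On $\Z$, the stationary field $e^{-ikvt}\eta_x(t)-\eta_x(0)$ has spectral density at frequency $k$ equal to
\[
2\sum_x\big(1-\cos k(x-vt)\big)S(x,t)=k^2\chi tD(t)+o(k^2),
\]
where we used $\sum_xS(x,t)=\chi$. Since $\eta_x(t)-\eta_x(0)=Q_{x-1}-Q_x$, this is also the spectral density at $k$ of
\[
(e^{-ikvt}-1)\,\eta_x(t)+(e^{ik}-1)\,Q_x=ikY_x+O(k^2).
\]
Letting $k\to0$ gives $\chi tD(t)=\sum_x\Cov(Y_0,Y_x)$. For $t\le N^{3/4}$, the locality statement above shows that this sum differs by $O(1)$ from its analogue on the ring. That analogue is $N^{-1}\Var(\sum_xY_x)$, and $\sum_xY_x=\mathcal Q_t-vt\sum_x\eta_x$.

\end{document}
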